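\documentclass[a4paper,reqno]{amsart}

\usepackage{amsmath,amsfonts,amssymb,mathrsfs}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\dif}{\mathrm{d}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\prob}{\mathbb{P}}
\newcommand{\sphere}{\widehat{\mathbb{C}}}
\DeclareMathOperator{\esp}{\mathbb{E}}
\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\diam}{diam}

\title{Conformal welding of two multiplicative cascades}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Two discs whose boundaries carry multiplicative cascades with H\"older
continuous weights can be glued conformally, mass against mass, for
almost every relative rotation, as soon as both cascades satisfy the
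Kahane--Peyri\`ere condition. The resulting Jordan curve is unique,
H\"older continuous and conformally removable.

Moreover, two independent Gaussian multiplicative chaos measures on the
circle can be welded, origin to origin, for all subcritical values of
the two parameters. For distinct non-zero parameters, this was known
only when both are small.
\end{abstract}

\maketitle

\section{A welding problem}\label{problem}

Identify $\T=\mathbb{R}/\mathbb{Z}$ with the unit circle, and let $\D_1$
and $\D_2$ be its inside and its outside in the Riemann
sphere~$\sphere$. We write $|x-y|$ for the distance on~$\T$ and $|E|$
for the Lebesgue measure of a set~$E$. A finite measure~$\nu$ on~$\T$,
with full support and no atom, defines the homeomorphism
$$h_\nu(x)=\nu([0,x])/\nu(\T)$$
of~$\T$.

A \emph{welding} of two increasing homeomorphisms $h_1$ and $h_2$
of~$\T$ is a continuous injection $\eta:\T\to\sphere$ such that
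$\eta\circ h_1$ and $\eta\circ h_2$ are the boundary values of conformal
maps $f_1$ and $f_2$ from $\D_1$ and $\D_2$ onto the two components of
$\sphere\setminus\eta(\T)$. We call it \emph{regular} if it has the
following three properties. The maps $\eta$, $f_1$ and $f_2$ are
H\"older continuous for the spherical metric. The curve $\eta(\T)$ is
conformally removable, that is, every homeomorphism of~$\sphere$ which
is conformal off the curve is a M\"obius map. Every other welding of
$h_1$ and $h_2$ is a M\"obius image of~$\eta$.

By a welding of two measures $\nu_1$ and $\nu_2$ \emph{with twist}
$\theta\in\T$, we mean a welding of $h_1=h_{\nu_1}$ and
$h_2=h_{\nu_2}+\theta$. Thus arcs of the same normalized mass are glued
together.
\medskip

A welding exists when $h_2^{-1}\circ h_1$ is quasisymmetric, but H\"older
continuity of this map and of its inverse is not enough~\cite{O}. The
distribution functions of Mandelbrot's cascades~\cite{M,KP} fall between
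these two classes. Barral, Peyri\`ere and Wen~\cite{BPW} found that,
when the cascade construction is iterated, they deviate from the
identity by a Gaussian process which lies just outside the Zygmund
class, the class of infinitesimal quasisymmetric deformations~\cite{R}.
We show that cascades can nevertheless be welded to each other, in the
whole range of non-degeneracy, when their weights vary continuously.

Let $b\ge2$ be an integer, and let $(W_n)_{n\ge1}$ be independent random
positive continuous functions on~$\T$ subject to four conditions.
\begin{itemize}
\item[(H1)] $\esp W_n(x)=1$ for all $n$ and~$x$.
\item[(H2)] The restrictions of $W_n$ to two closed sets at distance at
least $b^{-n}$ are independent.
\item[(H3)] For some $\alpha\in(0,1]$, the variables
$$A_n(x)=|\log W_n(x)|+\sup_{0<|y-x|\le b^{-n}}
\frac{|\log W_n(y)-\log W_n(x)|}{(b^n|y-x|)^\alpha}$$
satisfy $\sup_{n,x}\esp e^{qA_n(x)}<\infty$ for every $q>0$.
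\item[(H4)] $\limsup_n\sup_x\esp\bigl(W_n(x)\log W_n(x)\bigr)<\log b$.
\end{itemize}
The last one is the non-degeneracy condition of Kahane and
Peyri\`ere~\cite{KP}. Set $Q_{m,N}=\prod_{m<n\le N}W_n$. The measures
$Q_{m,N}(x)\,\dif x$ form a positive martingale in~$N$, so they almost
surely have a weak limit $\nu^m$ (see~\cite{K2}). We call $\nu=\nu^0$ a
\emph{continuous cascade}, and we note that $\nu^m=Q_{m,j}\,\nu^j$ for
$j\ge m$. The \emph{critical exponent} of~$\nu$ is
$$p^*=\sup\bigl\{p>1\ :\ \limsup\nolimits_n\sup\nolimits_x
\esp W_n(x)^p<b^{p-1}\bigr\}.$$
By (H3), (H4) and Taylor's formula at $p=1$, we have $p^*>1$. By
convexity, the inequality in braces holds for all $p\in(1,p^*)$.
\medskip

The main example is Kahane's Gaussian multiplicative chaos~\cite{K1}
with parameter $\gamma\in[0,\sqrt2)$, formally
$$\exp\bigl(\gamma X(x)-\tfrac12\gamma^2\esp X(x)^2\bigr)\,\dif x,
\qquad \esp X(x)X(y)=-\log|2\sin\pi(x-y)|.$$
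As we check in Section~\ref{gauss}, it is a random multiple of a
continuous cascade, with $p^*=2/\gamma^2$. The problem of welding such
measures goes back to Jones. Astala, Jones, Kupiainen and
Saksman~\cite{AJKS} solved it when one of the two measures is the
Lebesgue measure. For equal parameters, Sheffield~\cite{S} solved a
half-plane version by an exact coupling with the Schramm--Loewner
evolution; see~\cite{AHS} for loops. This coupling is specific to the
free field and to equal parameters. For two independent measures with
possibly distinct parameters, Kupiainen, McAuley and Saksman~\cite{KMS},
and Binder and Kojar~\cite{BK}, constructed the welding when both
parameters are small. To our knowledge, the rest of the subcritical
range has remained open.

\begin{theorem}[Welding of cascades]\label{th1}
Let $\nu_1$ and $\nu_2$ be two continuous cascades on the same
probability space, with critical exponents $p_1^*$ and~$p_2^*$. Their
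bases and laws may differ, and they need not be independent. With
probability~1,
\begin{enumerate}
\item for almost every twist, $\nu_1$ and $\nu_2$ have a regular
welding;
\item if $1/p_1^*+1/p_2^*<1$, they have a regular welding for every
twist.
\end{enumerate}
\end{theorem}

The Lebesgue measure is a continuous cascade with $p^*=\infty$, so the
second assertion extends the existence and uniqueness theorem
of~\cite{AJKS} to non-Gaussian weights. For two Gaussian chaos measures
its condition reads $\gamma_1^2+\gamma_2^2<2$. The next statement treats
the twist~$0$ without this restriction.

\begin{theorem}[Welding of Gaussian chaos]\label{th2}
Let $\nu_1$ and $\nu_2$ be independent Gaussian multiplicative chaos
measures on~$\T$, with arbitrary parameters
$\gamma_1,\gamma_2\in[0,\sqrt2)$. With probability~1, they have a regular
welding with twist~$0$.
\end{theorem}

As in \cite{AJKS,KMS}, which follow Lehto's method~\cite{L}, we surround
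each point by many annuli, and uniqueness comes from the theorem of
Jones and Smirnov~\cite{JS}. The use of a moment of order $p>1$ to beat
a union bound also appears in~\cite{AJKS}. The difficulty with two
cascades is that both must behave well at the same scale of mass. We
examine each of them separately, from a point drawn according to its
Peyri\`ere measure. For any $a<p^*$, the probability that the badly
behaved logarithmic scales of mass fill a total length~$\ell$ turns out
to be roughly at most $e^{-a\ell}$. So, however the two cascades share
the task, spoiling $n$ scales costs $e^{-an}$ with $a>1$, whereas there
are only $e^n$ arcs of mass $e^{-n}$ to deal with.

The curve itself is constructed in Section~\ref{limit}, as a limit of
analytic curves. Section~\ref{other} gives other examples and describes
the cases left open.

\section{Proof of Theorem~\ref{th1}}\label{proof1}

For a real function $\varphi$ on~$\T$, set
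$$D(\varphi)=\iint_{\T^2}\frac{|\varphi(x)-\varphi(y)|^2}{|x-y|^2}
\,\dif x\,\dif y.$$
Given $h_1$ and $h_2$, let $\capa(I)$ be the infimum of
$D(g\circ h_1)+D(g\circ h_2)$ over the Lipschitz functions~$g$ which
equal~1 on the arc~$I$ and vanish outside some arc of length~$1/4$. The
following deterministic criterion is proved in Section~\ref{limit}.

\begin{proposition}\label{criterion}
Suppose that $h_1$ and $h_2$ are H\"older continuous, and that
$\capa(I)\le C/\log(1/|I|)$ for some $C$ and all sufficiently short
arcs~$I$. Then $h_1$ and $h_2$ have a regular welding.
\end{proposition}

Until Corollary~\ref{joint}, we deal with a single continuous
cascade~$\nu$, and we fix $1<a<p<p^*$. When a point $x\in\T$ is
understood, we write
$$B_j=\{y\ :\ |y-x|\le b^{-j}\},\qquad
R_j=\{y\ :\ b^{-j-1}\le|y-x|\le b^{-j}\}.$$
For $j\ge3$, the two components of the ring $R_j$ are denoted by
$R_j^+$ and~$R_j^-$.

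For $n\le j$ we have $\sup_{B_j}W_n\le W_n(x)e^{sA_n(x)}$, with
$s=b^{-\alpha(j-n)}$. Since $e^{psA}\le1+se^{pA}$ and
$\esp W_n(x)^p\ge1$, condition (H3) gives
$\esp\sup_{B_j}W_n^p\le(1+Cs)\esp W_n(x)^p$. Hence there is $\tau>0$
such that
\begin{equation}\label{coarse}
\esp\sup_{B_j}Q_{m,j}^p\le C\,b^{(p-1-\tau)(j-m)}\qquad(0\le m\le j).
\end{equation}
We set $\beta=\tau/(2p)$. The next estimates are of a classical kind
(see \cite{KP,K1,Mo}).

\begin{proposition}\label{moments}
We have $\esp\nu^m(\dif x)=\dif x$. Moreover, uniformly in $m\ge0$ and
in the arc $I$ of length $b^{-m}$,
\begin{enumerate}
\item the supremum of $b^m\nu^m(J)\,(b^m|J|)^{-\beta}$ over the arcs
$J\subset I$ is bounded in~$L^p$;
\item $\bigl(b^m\nu^m(I)\bigr)^{-1}$ is bounded in $L^q$ for every
$q<\infty$.
\end{enumerate}
There is a non-random $\beta'$ such that, almost surely, for some
$c,C>0$ and all arcs~$J$,
\begin{equation}\label{biholder}
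c\,|J|^{\beta'}\le\nu(J)\le C\,|J|^\beta.
\end{equation}
\end{proposition}

\begin{proof}
We claim that $Z=b^m\int_IQ_{m,N}$ has a moment of order~$q$ bounded
uniformly in $m$, $N$ and~$I$, for $0<q\le p$. This is clear if $q\le1$.
Let $q\in(1,p]$, and assume the claim for $q-1$. We have
$$\esp Z^q=b^m\int_I\esp\bigl(Q_{m,N}(x)\,Z^{q-1}\bigr)\,\dif x.$$
For $x\in I$, we have $Z\le\sum_{j=m}^NU_j$, where
$$U_j=b^{m-j}\,Y_j\,\sup_{B_j}Q_{m,j},\qquad
Y_j=b^j\int_{R_j}Q_{j,N}\quad(j<N),\qquad Y_N=2.$$
By (H2), $Y_j$, $Q_{j,N}(x)$ and the function $Q_{m,j}$ are independent.
The induction hypothesis bounds $\esp Y_j^{q-1}$, and~(\ref{coarse})
holds with $q$ in place of~$p$ and some $\tau_q>0$. So
$\esp(Q_{m,N}(x)U_j^{q-1})\le Cb^{-\tau_q(j-m)}$. The claim follows, by
subadditivity if $q\le2$ and by Minkowski's inequality otherwise.

Uniform integrability now gives $\esp\nu^m(\dif x)=\dif x$. If
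$|J|=b^{-j}$ with $j\ge m$, the claim and~(\ref{coarse}) give
$\esp(b^m\nu^m(J))^p\le Cb^{-(1+\tau)(j-m)}$. Multiply by
$b^{\beta p(j-m)}$, and sum over $j$ and over the $b^{j-m}$ arcs of the
regular subdivision of~$I$. Since any subarc of~$I$ is covered by two
such arcs of comparable length, we get the first assertion.

It follows that $\prob(b^m\nu^m(I)\ge1/2)\ge c_0$ for some $c_0>0$. For
$k\ge1$, the arc~$I$ contains $\lfloor b^k/2\rfloor$ arcs of length
$b^{-m-k}$ at mutual distances at least $b^{-m-k}$. Their
$\nu^{m+k}$-masses are independent. Let $J$ be the first of them whose
mass is at least $b^{-m-k}/2$, if there is one. This choice is
independent of $Q_{m,m+k}$, and for each fixed~$J$ condition (H3) gives
$\esp\sup_JQ_{m,m+k}^{-q}\le C_q^k$. Therefore
$$\prob\bigl(b^m\nu^m(I)<\tfrac12b^{-k}e^{-k^2}\bigr)
\le(1-c_0)^{\lfloor b^k/2\rfloor}+C_q^ke^{-qk^2}$$
for every~$q$, which proves the second assertion.

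The upper bound in~(\ref{biholder}) is the first assertion for $m=0$.
The second assertion and (H3) give $\esp\nu(I)^{-1}\le C^{m+1}$. The
lower bound then follows from the Borel--Cantelli lemma applied to the
$b$-adic arcs.
\end{proof}

For $x\in\T$ and $j\ge3$, set $\widetilde R_j=R_j\cup R_{j+1}\cup
R_{j+2}$, and define $u_j$ and $v_j$ by
\begin{equation}\label{uv}
e^{-u_j}=2\sup_{J\subset\widetilde R_j}\frac{\nu(J)}{(b^j|J|)^\beta},
\qquad e^{-v_j}=\min\bigl(\nu(R_{j+2}^+),\nu(R_{j+2}^-)\bigr),
\end{equation}
the supremum being over arcs. Then $\nu(\widetilde R_j)\le e^{-u_j}$ and
$u_j<v_j$. Our main object is
$$\Gamma_{N,L}(x)=\Bigl|\,\bigcup\bigl\{[u_j,v_j]\ :\ 3\le j\le N,\
v_j-u_j>L\bigr\}\Bigr|.$$
It does not change when $\nu$ is multiplied by a constant, and it only
involves the restriction of~$\nu$ to $[x-\frac18,x+\frac18]$. Taking the
length of the union, rather than the sum of the lengths, is what allows
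every exponent $a<p^*$ in the next statement.

\begin{proposition}\label{key}
For every $\delta>0$, if $L$ is large enough, then for all $N$ and~$x$
$$\esp\int_\T e^{a\Gamma_{N,L}}\,\dif\nu\le e^{\delta N}
\qquad\text{and}\qquad\esp e^{a\Gamma_{N,L}(x)}\le e^{\delta N}.$$
\end{proposition}

\begin{proof}
Let $\prob_x$ be the probability under which the $W_n$ are independent
and the law of $W_n$ has density $W_n(x)$ with respect to its original
law. The Peyri\`ere measure $\prob(\dif\omega)\,\nu(\dif x)$ is equal to
$\dif x\,\prob_x(\dif\omega)$. Indeed, the two agree on functions of
$(x,W_1,\dots,W_m)$, because $\nu=Q_{0,m}\nu^m$ and
$\esp\nu^m(\dif x)=\dif x$. In particular, for almost every~$x$, the
cascade is defined and satisfies~(\ref{biholder}) $\prob_x$-almost
surely. It is thus enough to bound $\esp'e^{a\Gamma_{N,L}(x)}$, where
$\esp'$ is the expectation under $\prob$, or under $\prob_x$ for such
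an~$x$. No constant below depends on $x$, $N$ or~$L$.

Let $u_j'$ and $v_j'$ be given by~(\ref{uv}) with $b^j\nu^{j+3}$ in
place of~$\nu$. Set $\xi_j=\max(-u_j',0)$, $\zeta_j=\max(v_j',0)$, and
$$S_j=-\log\bigl(b^{-j}Q_{0,j}(x)\bigr),\qquad
\omega_j=\sup_{y\in B_j}\bigl|\log Q_{0,j+3}(y)-\log Q_{0,j}(x)\bigr|.$$
Since $\nu=Q_{0,j+3}\,\nu^{j+3}$, we have
\begin{equation}\label{inclusion}
[u_j,v_j]\subset[S_j-\omega_j-\xi_j,\ S_j+\omega_j+\zeta_j].
\end{equation}

Call a finite set $F$ of indices \emph{sparse} if its elements differ by
at least~4. The pair $(\xi_j,\zeta_j)$ depends only on the restrictions
to $\widetilde R_j$ of the $W_n$ with $n\ge j+4$. If $F$ is sparse and
$n$ is given, the set $\{x\}$ and the sets $\widetilde R_j$, for
$j\in F$ and $j+4\le n$, are at mutual distances at least $b^{-n}$. By
(H2), the pairs $(\xi_j,\zeta_j)$, $j\in F$, are therefore independent,
and their joint law is the same under $\prob_x$ as under~$\prob$. So
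Proposition~\ref{moments} gives, for $F$ sparse and $q>0$,
\begin{equation}\label{fine}
\esp'\exp\Bigl(p\sum_{j\in F}\xi_j\Bigr)\le C^{\#F},\qquad
\esp'\exp\Bigl(q\sum_{j\in F}\zeta_j\Bigr)\le C_q^{\#F}.
\end{equation}
The second bound extends to all finite sets~$F$, by splitting them into
residue classes modulo~4 and using H\"older's inequality.

Now set
$$\chi_j=\sum_{i\ge3,\ |i-j|\le3}
\bigl(|S_i-S_j|+\omega_i+\zeta_i\bigr).$$
We claim that, for every $q>0$ and every finite set~$F$,
\begin{equation}\label{light}
\esp'\exp\Bigl(q\sum_{j\in F}\chi_j\Bigr)\le C_q^{\#F}.
\end{equation}
Let $A_n^*=A_n(x)+\sup_{|y-x|\le b^{3-n}}|\log W_n(y)|$. Under both
probabilities, these variables are independent and, by (H3), have
uniformly bounded exponential moments of each order. We have
$$\omega_i\le C\sum_{n\le i+3}b^{-\alpha(i-n)}A_n^*
\qquad\text{and}\qquad|S_n-S_{n-1}|\le\log b+A_n^*.$$
Hence
$$\sum_{j\in F}\chi_j\le C\,\#F+C\sum_nc_nA_n^*+7\sum_{i\in F'}\zeta_i,$$
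where $\#F'\le7\,\#F$ and the $c_n$ are non-random, with $0\le c_n\le1$
and $\sum c_n\le C\,\#F$. Jensen's inequality gives
$\esp'e^{qc_nA_n^*}\le(\esp'e^{qA_n^*})^{c_n}$, so~(\ref{light}) follows
from the Cauchy--Schwarz inequality.

Among the indices $j\le N$ such that $v_j-u_j>L$, select one for which
$\xi_j$ is largest, discard those within distance~3 of it, and repeat.
The selected indices form a sparse set~$F$. If $i$ is discarded when $j$
is selected, or if $i=j$, then $\xi_i\le\xi_j$, and~(\ref{inclusion})
gives
$$[u_i,v_i]\subset[S_j-\xi_j-\chi_j,\ S_j+\chi_j].$$
So $\Gamma_{N,L}(x)\le\sum_{j\in F}(\xi_j+2\chi_j)$, and each term of
this sum exceeds~$L$. Fix $a'\in(a,p)$. Summing over all sparse subsets
of $\{3,\dots,N\}$, including the empty one, we get
$$e^{a\Gamma_{N,L}(x)}\le\sum_Fe^{-(a'-a)L\,\#F}
\exp\Bigl(a'\sum_{j\in F}(\xi_j+2\chi_j)\Bigr).$$
By~(\ref{fine}), (\ref{light}) and H\"older's inequality with exponent
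$p/a'$, the last exponential has expectation at most $C^{\#F}$.
Therefore
$$\esp'e^{a\Gamma_{N,L}(x)}\le\bigl(1+Ce^{-(a'-a)L}\bigr)^N.\qedhere$$
\end{proof}

The next two lemmas are deterministic. In them, $\nu$ is normalized to
be a probability and satisfies~(\ref{biholder}). For $j\ge3$, set
$$\Lambda_j=-\log\sum_{i\ge j}e^{-u_i},\qquad V_j=\min_{i\ge j}v_i,
\qquad H_j=[\Lambda_j,V_j].$$
By~(\ref{biholder}), we have, uniformly in~$x$,
\begin{equation}\label{linear}
j\beta\log b-C\le\Lambda_j\le u_j<v_j\le j\beta'\log b+C.
\end{equation}
We say that a real number $s$ is \emph{$M$-good} at~$x$ if $[s,s+1]$
meets $H_j$ for at most $M$ indices~$j$, and $|H_j|\le M$ for each of
them. Fix an integer $\kappa>\beta'/(\beta^2\log b)$.

\begin{lemma}\label{good}
Given $\varepsilon\in(0,1/4)$ and $L$, there exists $M$ such that, for
all large~$n$ and all~$x$, the set of $s\in[0,n]$ which are not $M$-good
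at~$x$ has measure at most
$$(1+2\varepsilon)\,\Gamma_{\kappa n,L}(x)+2\varepsilon n.$$
\end{lemma}

\begin{proof}
Only the indices $j$ with $\Lambda_j\le n+1$ matter. For such a~$j$ and
$n$ large, (\ref{linear}) shows that $\Lambda_i\le V_j$ implies
$i\le\kappa n$. The interval $[s,s+1]$ meets $H_j$ exactly when $s$
belongs to $H_j'=[\Lambda_j-1,V_j]$. Let $L'$ be large in terms of
$\varepsilon$, $\kappa$ and~$L$, and write $\ell=|H_j|$. We distinguish
three kinds of indices.

Suppose first that $\ell>L'$ and $u_i\le\Lambda_j+\varepsilon\ell$ for
some $i\ge j$. Then $i\le\kappa n$ and $v_i\ge V_j$. So
$v_i-u_i\ge(1-\varepsilon)\ell>L$ and, as $L'$ is large,
$$H_j'\subset[u_i-2\varepsilon(v_i-u_i),\ v_i].$$
Extending finitely many intervals to the left by the fraction
$2\varepsilon$ of their lengths extends each component of their union by
at most the same fraction. Hence the union of these $H_j'$ has measure
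at most $(1+2\varepsilon)\Gamma_{\kappa n,L}(x)$.

Suppose next that $\ell>L'$ and $u_i>\Lambda_j+\varepsilon\ell$ for all
$i\ge j$. Then $e^{-\Lambda_{j+k}}\ge e^{-\Lambda_j}/2$ for
$0\le k\le e^{\varepsilon\ell}/2$. So $H_j$ contains at least
$e^{\varepsilon\ell}/2\ge2\kappa|H_j'|/\varepsilon$ of the points
$\Lambda_i$, $i\le\kappa n$. The union of these $H_j'$ is covered by a
subfamily in which no three intervals overlap, so it has measure at most
$\varepsilon n$.

Finally, the intervals $H_j'$ with $\ell\le L'$ have total length at
most $\kappa n(L'+1)$. If $M\ge\kappa(L'+1)/\varepsilon$, the points
lying in more than $M$ of them form a set of measure at most
$\varepsilon n$. Every $s\in[0,n]$ outside our three sets is $M$-good.
\end{proof}

Choose $s_0$ so that $e^{-s_0}$ is less than $1/8$ and less than the
mass of any arc of length~$b^{-4}$.

\begin{lemma}\label{energy}
Let $s_1,\dots,s_m\ge s_0$ be $M$-good at~$x$ and at mutual distances at
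least~1. Let $h=h_\nu+\theta$ for some $\theta\in\T$, and set
$$G(s)=\frac1m\sum_{k=1}^m\min\bigl(1,(s-s_k)_+\bigr),\qquad
g(t)=G\bigl(-\log|t-h(x)|\bigr).$$
Then $D(g\circ h)\le CMe^{2M}/m$, where $C$ depends only on $b$
and~$\beta$.
\end{lemma}

\begin{proof}
The function $\varphi=g\circ h$ vanishes outside~$B_4$. On $B_3$ it
equals $G\circ\lambda$, where $e^{-\lambda(y)}$ is the mass of the short
arc between $x$ and~$y$. Let $D_j$ be the part of the integral
$D(\varphi)$ over $(R_j\cup R_{j+1})^2$. We first check that
\begin{equation}\label{rings}
D(\varphi)\le C\sum_{j\ge3}D_j.
\end{equation}
The mean of $|\varphi(y)-\varphi(y')|^2$ over $R_l\times R_{l+1}$ is at
most $CD_l$. Inserting a uniform point of each intermediate ring, we see
that its mean over $R_i\times R_j$ is at most
$C(j-i)\sum_{i\le l<j}D_l$. If $j\ge i+2$, these two rings are at
distance at least $b^{-i-2}$, so $R_i\times R_j$ contributes at most
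$Cb^{i-j}(j-i)\sum_{i\le l<j}D_l$ to $D(\varphi)$. These bounds add up
to at most $C\sum D_l$. Since $\varphi$ vanishes on $R_3$ and
outside~$B_3$, the contribution of $(\T\setminus B_3)\times\T$ is at
most $C$ times that of $R_3\times B_4$. This proves~(\ref{rings}).

For $y\in R_j\cup R_{j+1}$, the arc between $x$ and~$y$ lies in~$B_j$
and contains a component of $R_{i+2}$ for every $i\ge j$. Hence
$\lambda(y)\in H_j$. So $D_j=0$ unless $H_j$ meets one of the intervals
$[s_k,s_k+1]$. This leaves at most $Mm$ indices, and each of them
satisfies $V_j-u_j\le|H_j|\le M$.

Fix one of these indices, and note that $G$ is $(1/m)$-Lipschitz. If $y$
and $y'$ lie in different components of $R_j\cup R_{j+1}$, then
$|\lambda(y)-\lambda(y')|\le M$ and $|y-y'|\ge b^{-j-2}$. These pairs
contribute at most $CM^2/m^2$ to~$D_j$. If $y$ and $y+r$ lie in the same
component, then
$|\lambda(y+r)-\lambda(y)|\le e^{V_j}\nu([y,y+r])$. Integrating over
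such~$y$, we get
$$\int\nu([y,y+r])^2\,\dif y\le e^{-u_j}(b^jr)^\beta
\int\nu([y,y+r])\,\dif y\le e^{-2u_j}(b^jr)^\beta\,r.$$
Integration against $r^{-2}\dif r$ on $(0,b^{-j})$ shows that these
pairs contribute at most $Ce^{2M}/m^2$. Thus $D_j\le Ce^{2M}/m^2$,
and~(\ref{rings}) gives the result.
\end{proof}

We return to two cascades, with $h_1=h_{\nu_1}$ and
$h_2=h_{\nu_2}+\theta$. We fix $1<a_i<p_i<p_i^*$, take a value
of~$\kappa$ which suits both, and write $\Gamma^1$ and $\Gamma^2$ for
the two functions~$\Gamma$. For $\varepsilon\in(0,1/14)$ and $L>0$, set
\begin{align*}
\mathscr{B}_n&=\bigl\{(x_1,x_2)\in\T^2\ :\ \Gamma^1_{\kappa n,L}(x_1)
+\Gamma^2_{\kappa n,L}(x_2)>(1-7\varepsilon)n\bigr\},\\
T_n(\theta)&=\bigl\{t\in\T\ :\
(h_1^{-1}(t),h_2^{-1}(t))\in\mathscr{B}_n\bigr\}.
\end{align*}

\begin{corollary}\label{joint}
Almost surely, there exists $C$ such that, for all large~$n$,
all~$\theta$ and all $t\notin T_n(\theta)$,
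$$\capa\bigl([t-e^{-n-1},t+e^{-n-1}]\bigr)\le C/n.$$
\end{corollary}

\begin{proof}
We have $(1+2\varepsilon)(1-7\varepsilon)+4\varepsilon\le1-\varepsilon$.
Take $M$ and $s_0$ which suit both cascades. By Lemma~\ref{good}, the
numbers $s\in[s_0,n]$ which are $M$-good both for $\nu_1$ at
$h_1^{-1}(t)$ and for $\nu_2$ at $h_2^{-1}(t)$ form a set of measure at
least $\varepsilon n-s_0$. Some translate of $\mathbb{Z}$ therefore
contains $m\ge\varepsilon n-s_0$ of them. The corresponding function~$g$
of Lemma~\ref{energy} is the same for both cascades. It is Lipschitz,
equals~1 within distance $e^{-n-1}$ of~$t$, and vanishes beyond
distance~$1/8$. That lemma bounds its two energies by~$C/n$.
\end{proof}

We can now prove Theorem~\ref{th1}. If $|T_n(\theta)|=o(e^{-n})$, then,
for $n$ large, every arc of length $e^{-n-1}$ contains a point outside
$T_n(\theta)$. By Corollary~\ref{joint} it has capacity at most $C/n$,
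and Proposition~\ref{criterion} provides a regular welding.

Let $a=\min(a_1,a_2)$, and take $\varepsilon$ so small that
$a(1-7\varepsilon)\ge1+4\varepsilon$. Choose $L$ by
Proposition~\ref{key}, with $\delta=\varepsilon/(2\kappa)$. By the
Borel--Cantelli lemma, almost surely,
\begin{equation}\label{quenched}
\int_\T\exp\bigl(a_i\Gamma^i_{\kappa n,L}\bigr)\,\dif\nu_i
=O(e^{\varepsilon n})\qquad(i=1,2).
\end{equation}
Markov's inequality then gives
\begin{equation}\label{pairs}
\nu_1\otimes\nu_2(\mathscr{B}_n)=O\bigl(e^{-(1+2\varepsilon)n}\bigr).
\end{equation}
Now $h_i$ maps the normalized measure $\nu_i$ to the Lebesgue measure,
so
$$\int_\T|T_n(\theta)|\,\dif\theta
=\frac{\nu_1\otimes\nu_2(\mathscr{B}_n)}{\nu_1(\T)\,\nu_2(\T)}.$$
Hence $\sum e^n|T_n(\theta)|<\infty$ for almost every~$\theta$, which
proves the first assertion.

Under the hypothesis of the second one, we can choose the $a_i$ and
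$\varepsilon$ so that, in addition,
$(1+2\varepsilon)(1/a_1+1/a_2)\le1-7\varepsilon$. If $t\in T_n(\theta)$,
then $\Gamma^i_{\kappa n,L}(h_i^{-1}(t))>(1+2\varepsilon)n/a_i$ for
$i=1$ or $i=2$. So~(\ref{quenched}) gives
$|T_n(\theta)|=O(e^{-(1+\varepsilon)n})$ for every~$\theta$.\qed

\section{Proof of Theorem~\ref{th2}}\label{gauss}

We first write Gaussian chaos as a continuous cascade, with a form of
the white noise decomposition used in~\cite{AJKS}. For $n\ge1$ and
$|x|\le1/2$, set
$$K_n(x)=\int_{2^{-n-1}}^{2^{-n}}(r-|x|)_+\,
\frac{\pi^2\,\dif r}{\sin^2\pi r}.$$
Since $(r-|x|)_+$ is the autocorrelation of an arc, $K_n$ is the
covariance of a stationary centered Gaussian process $X_n$ on~$\T$. We
take these processes independent, and set
$$W_n=\exp\bigl(\gamma X_n-\gamma^2K_n(0)/2\bigr).$$
As $K_n$ vanishes for $|x|\ge2^{-n}$, conditions (H1) and (H2) hold with
$b=2$. We have $K_n(0)\to\log2$ and $K_n(0)-K_n(x)\le C2^n|x|$. So the
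Kolmogorov criterion and Fernique's theorem give (H3) for any
$\alpha<1/2$. Also (H4) holds when $\gamma^2<2$, and $p^*=2/\gamma^2$.

Taylor's formula at $1/2$ gives $\sum_nK_n(x)=-\log|\sin\pi x|$. This is
the covariance of the field $X$ plus an independent Gaussian constant.
The law of a subcritical chaos does not depend on the approximation used
to define it~\cite{K1,Sh}. So, after normalization, this cascade has the
same law as the chaos of Section~\ref{problem}.
\medskip

Let $\nu_1$ and $\nu_2$ be two independent cascades of this form. If
$\gamma_1=0$, the second assertion of Theorem~\ref{th1} applies, so we
suppose $\gamma_1>0$. We take $\theta=0$ and keep the non-random
parameters $\varepsilon$, $\kappa$ and $L$ for which~(\ref{pairs})
holds. The randomness of the total mass will play the part of the twist.

\begin{proposition}\label{dilation}
Almost surely,
$$\bigl|\{t\in T_n(0)\ :\ |t|\ge e^{-\varepsilon n}/\nu_1(\T)\}\bigr|
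=o(e^{-n}).$$
\end{proposition}

\begin{proof}
Write $\phi(x)=\nu_1([0,x])$. For $\sigma>0$, let $m_n(\sigma)$ be the
$\nu_1$-measure of the set of $x\in[0,1/2]$ such that
$$e^{-\varepsilon n}\le\phi(x)\le1/\sigma\qquad\text{and}\qquad
\bigl(x,h_2^{-1}(\sigma\phi(x))\bigr)\in\mathscr{B}_n.$$
The change of variable $t=\sigma\phi(x)$, for fixed~$x$, gives
$$\int_0^\infty m_n(\sigma)\,\dif\sigma\le e^{\varepsilon n}\,
\frac{\nu_1\otimes\nu_2(\mathscr{B}_n)}{\nu_2(\T)}
=O\bigl(e^{-(1+\varepsilon)n}\bigr).$$
So, almost surely, the set $\mathscr{N}$ of those $\sigma$ for which
$\sum e^nm_n(\sigma)=\infty$ is Lebesgue null. This set is determined by
$\nu_2$ and by the restriction of $\nu_1$ to $[-\frac18,\frac58]$.

Let $\psi\ge0$ be a non-zero smooth function supported in
$(\frac58,\frac78)$. Replacing $\nu_1$ by $e^{s\psi}\nu_1$ does not
change $\mathscr{N}$, and the smooth function
$s\mapsto1/\int e^{s\psi}\dif\nu_1$ has a non-vanishing derivative. By
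Fubini's theorem, there is a non-random $s$ such that, almost surely,
$1/\int e^{s\psi}\dif\nu_1\notin\mathscr{N}$.

The Fourier coefficients of $K_1$ are positive and, for $k\ne0$,
$$\widehat K_1(k)=\frac1{k^2}\int_{1/4}^{1/2}
\frac{\sin^2\pi kr}{\sin^2\pi r}\,\dif r\ge\frac c{k^2}.$$
Hence $\psi$ belongs to the Cameron--Martin space of~$X_1$. By
independence, the pairs $(e^{s\psi}\nu_1,\nu_2)$ and $(\nu_1,\nu_2)$
thus have equivalent laws. It follows that
$1/\nu_1(\T)\notin\mathscr{N}$ almost surely. This is the required
estimate for $t\in h_1([0,1/2])$. The other half of the circle is
treated in the same way, with masses counted from~0 in the opposite
direction.
\end{proof}

It remains to deal with the origin. By the second inequality of
Proposition~\ref{key},
$$\prob\bigl(\Gamma^i_{\kappa n,L}(0)>n/4\bigr)
\le e^{\varepsilon n/2-n/4}.$$
So, almost surely, $0\notin T_n(0)$ for all large~$n$.

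Let $I$ be an arc of length $e^{-n-1}$, with $n$ large. If its distance
to~0 is at least $e^{-\varepsilon n}/\nu_1(\T)$, it contains a point
outside $T_n(0)$ by Proposition~\ref{dilation}. Otherwise, it lies
within distance $e^{-k-1}$ of~0, where
$k=\lfloor\varepsilon n/2\rfloor$, and $0\notin T_k(0)$. In both cases
Corollary~\ref{joint} gives $\capa(I)\le C/n$, and
Proposition~\ref{criterion} completes the proof.\qed

\section{The curve as the limit of analytic curves}\label{limit}

Distances and diameters on $\sphere$ are spherical. We use four known
facts.
\begin{itemize}
\item[(a)] Two increasing real-analytic diffeomorphisms of~$\T$ have a
welding, which is an analytic curve. This follows from the
uniformization theorem.
\item[(b)] The harmonic extension of a continuous function $\varphi$ to
$\D_1$ or $\D_2$ has Dirichlet integral at most $CD(\varphi)$, by
Douglas' formula.
\item[(c)] There is a positive non-increasing function $\Phi$, with
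$\Phi(0+)=\infty$ and $\Phi(t)\ge c/\log t$ for $t\ge2$, which has the
following property. Let $E$ and $F$ be continua in~$\sphere$, of
diameters at least~$r$ and at distance $d>0$. If a continuous function
$U\in W^{1,2}(\sphere)$ equals 1 on~$E$ and 0 on~$F$, then
$\int|\nabla U|^2\ge\Phi(d/r)$. This is the Loewner estimate; see
\cite[Sections~2 and~3]{HK}.
\item[(d)] If a conformal map from $\D_1$ onto a bounded Jordan domain
is H\"older continuous, the boundary of this domain is conformally
removable \cite[Corollary~2]{JS}.
\end{itemize}

\begin{proof}[Proof of Proposition~\ref{criterion}]
Lift $h_i$ to~$\mathbb{R}$, and let $h_i^k$ be obtained by convolving
$h_i-\mathrm{Id}$ with the Poisson kernel of radius $1-1/k$ and adding
back the identity. These are real-analytic diffeomorphisms. They
converge uniformly to~$h_i$ and satisfy the same H\"older condition, of
exponent $\beta$ say. Let $\eta_k$ be a welding of $h_1^k$ and $h_2^k$,
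with conformal maps $f_1^k$ and $f_2^k$, normalized so that $\eta_k$
sends $0$, $1/3$ and $2/3$ to the three cube roots of unity.

For $0<r<1$, monotonicity gives
$$\int_0^1\bigl(h_i^k(x+r)-h_i^k(x)\bigr)^2\dif x
\le Cr^\beta\int_0^1\bigl(h_i^k(x+r)-h_i^k(x)\bigr)\dif x
=Cr^{1+\beta}.$$
So, if $g$ is Lipschitz, a small neighborhood of the diagonal
contributes little to $D(g\circ h_i^k)$, uniformly in~$k$. Hence
$D(g\circ h_i^k)\to D(g\circ h_i)<\infty$. Let $U_k$ be the continuous
function on $\sphere$ which is harmonic off $\eta_k(\T)$ and satisfies
$U_k\circ\eta_k=g$. By (b) and conformal invariance it has finite energy
on both sides of this analytic curve. So it belongs to
$W^{1,2}(\sphere)$, and
\begin{equation}\label{test}
\limsup_{k\to\infty}\int|\nabla U_k|^2
\le C\bigl(D(g\circ h_1)+D(g\circ h_2)\bigr)<\infty.
\end{equation}

Let $I$ be a short closed arc, and let $g$ be nearly optimal for
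$\capa(I)$. It vanishes on an arc of length~$3/4$, whose image under
$\eta_k$ contains two cube roots of unity. Therefore (c), (\ref{test})
and the hypothesis give
$$\limsup_{k\to\infty}\diam\eta_k(I)\le C|I|^c$$
for some $c>0$ and $C$ independent of~$I$. Thus the sequence $(\eta_k)$
is equicontinuous, and a subsequence converges uniformly to a
non-constant H\"older continuous map~$\eta$. We work along this
subsequence.

Suppose that a fiber $\eta^{-1}(z)$ has more than one point. Being a
proper closed subset of~$\T$, it has two distinct boundary points. Take
disjoint closed arcs $I$ and $I'$ centered at these points, and a
Lipschitz function~$g$ equal to 1 on~$I$ and to 0 on~$I'$. Since $\eta$
is constant on neither arc, the diameters of $\eta_k(I)$ and
$\eta_k(I')$ stay bounded below, while their distance tends to~0. By (c)
this contradicts~(\ref{test}). So $\eta$ is injective.

After a M\"obius change of coordinate, we may assume that $\eta$ lies in
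$\mathbb{C}\setminus\{0\}$ and winds once, positively, around~0. The
same then holds for $\eta_k$ with $k$ large, so $f_1^k(z)$ and
$1/f_2^k(1/z)$ are bounded holomorphic functions on~$\D_1$. Their
boundary values converge uniformly. By the maximum principle, they
converge uniformly on the closed disc. The resulting maps $f_1$ and
$f_2$ have boundary values $\eta\circ h_1$ and $\eta\circ h_2$. By the
argument principle, they are conformal maps onto the two sides of the
curve. Hence $\eta$ is a welding.

A holomorphic function on the disc, continuous up to the boundary and
with H\"older boundary values, is H\"older continuous. So $f_1$ and
$f_2$ are H\"older continuous, and the curve is removable by~(d). If
$\tilde f_1$ and $\tilde f_2$ come from another welding, the maps
$\tilde f_i\circ f_i^{-1}$ agree on the curve. They define a
homeomorphism of $\sphere$ which is conformal off the curve, hence a
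M\"obius map.
\end{proof}

\begin{remark}
By uniqueness, the whole sequence $(\eta_k)$ converges. In particular,
the normalized curve is a measurable function of the two measures and of
the twist.
\end{remark}

\section{Other cascades}\label{other}

Let $W$ be a random variable of mean~1, bounded away from 0
and~$\infty$, with $\esp(W\log W)<\log b$. Place independent copies
of~$W$ at the multiples of $b^{-n-1}$, and let $W_n$ interpolate
linearly between them. Conditions (H1) to (H3) are immediate, and (H4)
follows from Jensen's inequality. So Theorem~\ref{th1} applies to these
interpolated Mandelbrot cascades.

One may instead interpolate independent standard normal variables. This
gives processes $X_n$ whose partial sums are a continuous version of the
additive cascade of~\cite{BPW}. The weights
$\exp(\gamma X_n-\frac12\gamma^2\esp X_n^2)$ satisfy our hypotheses when
$|\gamma|<\sqrt{2\log b}$.

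Products of pulses, in the spirit of~\cite{BM}, are also covered. Let
$\Pi_n$ be independent Poisson processes on~$\T$ with intensities
$\rho b^n$, and let $\psi$ be a H\"older function on $\mathbb{R}$
supported in $[-\frac12,\frac12]$. The formula
$$\log W_n(x)=\sum_{y\in\Pi_n}\psi\bigl(b^n(x-y)\bigr)
-\rho\int(e^\psi-1)$$
defines a continuous cascade when
$\rho\int(\psi e^\psi-e^\psi+1)<\log b$.

\begin{remark}
Two cases are not settled here. One is the critical case, where no
exponent $a>1$ is available. The other is the cascade with step weights
of \cite{M,KP,BPW}, which violates (H3). There, the logarithmic masses
on the two sides of a $b$-adic point follow independent random walks.
This is the mechanism that keeps the limit process of~\cite{BPW} out of
the Zygmund class, and it invalidates the estimate~(\ref{light}).
\end{remark}

\end{document}
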